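\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\conc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\av}{\overline}
\DeclareMathOperator{\spt}{supp}

\begin{document}

\title[Nonlocal Poisson equations with measure data]{Uniqueness for nonlinear nonlocal Poisson equations with arbitrary measure data}
\author{Claude}
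\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for equations of fractional $p$-Laplace type is well posed for every finite signed measure, on every bounded open set, and for all $0<s<1$ and $1<p<\infty$. Uniqueness holds among all distributional solutions whose truncations at height $k$ have energy $O(k)$, provided that this energy does not concentrate on the boundary. The proviso can be dropped if the complement has positive lower density, and $O(k)$ cannot in general be replaced by $O(k^{1+\epsilon})$. In particular, the solutions obtained as limits of approximations by Kuusi, Mingione and Sire are unique. The coefficients are only measurable, and the nonlinearity need not be homogeneous. The proof rests on a Kato inequality for functions of infinite energy, which also gives a comparison principle for fractional superharmonic functions and uniqueness in the whole space.
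\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$, $n\ge1$, be bounded and open, and let $0<s<1$ and $1<p<\infty$. We study the problem
\begin{equation}\label{eqn:DP}
\begin{cases}
\cL u=\mu&\text{in }\Omega,\\
u=h&\text{in }\R^n\setminus\Omega,
\end{cases}
\end{equation}
where $\mu$ is a finite signed Radon measure and
\[
\langle\cL u,\varphi\rangle
=\iint_{\R^n\times\R^n}
\frac{\Phi(x,y,u(x)-u(y))\,(\varphi(x)-\varphi(y))}{|x-y|^{n+sp}}\,dx\,dy .
\]
The function $\Phi$ is measurable in $(x,y)$, and it is uniformly monotone and uniformly continuous in the last variable, with growth of order $p-1$ (see Section \ref{sec:setting}). The choice $\Phi=|t|^{p-2}t$ gives the fractional $p$-Laplacian.

Kuusi, Mingione and Sire \cite{KMS} developed the existence and potential theory for \eqref{eqn:DP}. Following Boccardo and Gallou\"et \cite{BG}, they work with solutions obtained as limits of approximations (SOLA); see also \cite{Gkikas}. Uniqueness is known for the fractional Laplacian by duality \cite{KPU,CV}, and for nonnegative integrable data in the class of entropy solutions \cite{AAB}. Recently Hara \cite{Hara} obtained global H\"older solvability, and uniqueness on bounded sets, for fractional Laplacians and nonlinear Dirichlet-to-Neumann operators. There the measure satisfies a Morrey condition, so that the solutions are bounded, and the extension method does not apply to the integral operator $\cL$ when $p\ne2$. To our knowledge, uniqueness for a general measure has remained open when $p\ne2$ and $sp<n$, even for the fractional $p$-Laplacian in a ball.

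The difficulty is familiar from second order equations. The uniqueness theorems in \cite{BBGGPV,BGO} exclude measures that charge sets of zero capacity. The theorem for renormalized solutions in \cite{DMOP} allows such measures but assumes additional information on the difference of the two solutions. The case $p=n$ is treated in \cite{GIS,DHM}, and entire solutions in \cite{PV}. By Serrin's example \cite{Serrin}, some restriction on distributional solutions is needed even for linear equations.

In this paper, we prove that \eqref{eqn:DP} is well posed for every finite measure. Write $T_ku=\max\{-k,\min\{u,k\}\}$, and suppose for the moment that $h=0$ and $\Omega$ is a Lipschitz domain. We show that \emph{there is exactly one distributional solution such that}
\begin{equation}\label{eqn:class}
T_ku\in W^{s,p}_0(\Omega)\quad(k>0),\qquad
\sup_{k\ge1}\frac1k\iint\frac{|T_ku(x)-T_ku(y)|^p}{|x-y|^{n+sp}}\,dx\,dy<\infty .
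\end{equation}
This is the usual a priori estimate; no entropy or renormalization condition is imposed. On an arbitrary bounded open set the same is true if the energies in \eqref{eqn:class} do not concentrate on $\partial\Omega$. The solution is monotone in the data and continuous under weak convergence of tight sequences of measures (Theorem \ref{thm:main}). In particular, SOLA are unique (Corollary \ref{cor:sola}). Remarks \ref{rem:sharp} and \ref{rem:puncture} show that the restrictions on the growth and on the concentration of the energy are both needed. We also obtain a comparison principle for fractional superharmonic functions with locally finite Riesz measures (Corollary \ref{cor:superharmonic}) and unique solvability in $\R^n$ (Theorem \ref{thm:entire}).

These results follow from a Kato inequality, which allows us to test $\cL u\le\cL v$ with $T_1((u-v)_+)$. The possible error in this test is a measure $\sigma^+$ carried by the singular set of $u$ and $v$. If it charged a small ball, then both $\{u>v\}$ and $\{u\le v\}$ would have to transport flux out of or into that ball. Since the operator is nonlocal, a comparable flux would then pass directly between the two sets. The latter flux is absolutely continuous, whereas $\sigma^+$ is singular, and a summation over scales gives $\sigma^+=0$. The argument uses neither homogeneity nor regularity theory.

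Several ingredients have known antecedents. The interaction between a level set and its complement is exploited in nonlocal De Giorgi theory \cite{CCV,Cozzi}. Cutting off along level sets of a maximal function comes from the theory of very weak solutions \cite{Lewis,DHM}. Concentration of truncated energies is the basis of \cite{DMOP}, and our summation over scales is modeled on Wolff's inequality \cite{HW}.

Section 2 fixes the assumptions and derives estimates from the growth of the truncated energies. Section 3 proves the Kato inequality. Section 4 is devoted to the Dirichlet problem, and Section 5 to locally finite measures and entire solutions.

\section{Preliminaries and truncation estimates}

\subsection{Operators and function spaces}\label{sec:setting}
We put $q=p-1$ and $p'=p/q$, and
\[
d\kappa=\frac{dx\,dy}{|x-y|^{n+sp}},\qquad dm=\frac{dx}{(1+|x|)^{n+sp}} .
\]
Double integrals are over $\R^n\times\R^n$ unless a domain is indicated. A radius is \emph{dyadic} if it is an integer power of $2$, and sums over radii always run over dyadic radii. The mean of $f$ on a ball $B$ is $f_B=\fint_Bf\,dx$. We write
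\[
\delta f(x,y)=f(x)-f(y),\qquad \av f(x,y)=\tfrac12(f(x)+f(y)),
\]
so that $\delta(fg)=\av f\,\delta g+\av g\,\delta f$. Set $[f]_N^p=\iint_{N\times N}|\delta f|^p\,d\kappa$ and $[f]=[f]_{\R^n}$. The space $W^{s,p}_0(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $W^{s,p}(\R^n)$. For the fractional Sobolev and Rellich theorems, see \cite{DPV}.

We assume that $\Phi(x,y,t)$ is measurable in $(x,y)$ and nondecreasing in $t$, that $\Phi(x,y,0)=0$, and that
\begin{equation}\label{eqn:growth}
\Lambda^{-1}|t|^p\le\Phi(x,y,t)\,t\le\Lambda|t|^p .
\end{equation}
We also assume that for every $\tau>0$ there is $C_\tau$ such that
\begin{align}
|t-t'|^q&\le\tau(|t|+|t'|)^q+C_\tau|\Phi(x,y,t)-\Phi(x,y,t')|,\label{eqn:monotone}\\
|\Phi(x,y,t)-\Phi(x,y,t')|&\le\tau(|t|+|t'|)^q+C_\tau|t-t'|^q\label{eqn:continuous}
\end{align}
for all $x,y,t,t'$. In particular, $\Phi$ is continuous and strictly increasing in $t$. These inequalities follow from the standard condition
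\begin{equation}\label{eqn:standard}
C^{-1}(|t|+|t'|)^{p-2}\le\frac{\Phi(x,y,t)-\Phi(x,y,t')}{t-t'}\le C(|t|+|t'|)^{p-2},
\end{equation}
as one sees by distinguishing whether or not $|t-t'|/(|t|+|t'|)$ is small. Replacing $\Phi$ by $\frac12(\Phi(x,y,t)-\Phi(y,x,-t))$ changes neither $\cL$ nor the hypotheses. We may therefore assume that $\Phi(\delta u):=\Phi(x,y,\delta u(x,y))$ is antisymmetric in $(x,y)$. Equations and inequalities for $\cL u$ are understood in the sense of distributions.

Changing a function far away changes $\cL u$ by an integrable function. More precisely, let $N_0\Subset N$ be bounded open sets, and let $u,\tilde u\in L^q(m)$ agree on $N$. Then
\begin{equation}\label{eqn:far}
\iint(\Phi(\delta\tilde u)-\Phi(\delta u))\,\delta\psi\,d\kappa=\int_{N_0}f_u\psi\,dx
\end{equation}
for all bounded measurable $\psi$ vanishing outside $N_0$, with absolute convergence. Here $f_u(x)=2\int_{\R^n\setminus N}(\Phi(\delta\tilde u)-\Phi(\delta u))|x-y|^{-n-sp}\,dy$, and $f_u\in L^1(N_0)$ by \eqref{eqn:growth}.

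Let $\cT$ be the set of measurable functions $u:\R^n\to\R$ with bounded support such that
\[
\sup_{k\ge1}k^{-1}[T_ku]^p<\infty .
\]
We write $u\in\cT_0(\Omega)$ if, in addition, $T_ku\in W^{s,p}_0(\Omega)$ for all $k>0$. The set $\cT_{\loc}(\Omega)$ consists of all $u\in L^q(m)$ such that $\sup_{k\ge1}k^{-1}[T_ku]_N^p<\infty$ for every open $N\Subset\Omega$. The \emph{concentration} of $u\in\cT$ on a compact set $E$ is
\[
\conc(u,E)=\inf_{N\supset E,\ N\text{ open}}\ \limsup_{k\to\infty}k^{-1}[T_ku]_N^p .
\]
Finally, the complement of $\Omega$ has positive lower density at $\xi$ if
\begin{equation}\label{eqn:density}
\liminf_{r\downarrow0}r^{-n}|B(\xi,r)\setminus\Omega|>0 .
\end{equation}

\subsection{Estimates for truncations}
Fix $a\in(s,1)$ and $\gamma\in(0,sp)$ with $\gamma q<(a-s)p$. The Sobolev--Poincar\'e inequality of order $s-\gamma/p$ provides $\chi>1$ such that, on every ball $B$ of radius $r$,
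\begin{equation}\label{eqn:sobolev}
\left(\fint_B|f-f_B|^{p\chi}\,dx\right)^{1/\chi}
\le Cr^{sp-n}\iint_{B\times B}|\delta f|^p\Big(\frac{|x-y|}r\Big)^\gamma d\kappa .
\end{equation}
With $\chi'=\chi/(\chi-1)$, put
\[
b=1+\frac1{p\chi'},\qquad\beta=\frac q{q+b}.
\]
Then $\beta<1/p'$ and $q/\beta=q+b\le pb<p\chi$. For $k\ge1$, define
\[
\Theta_k(t)=(1-\beta)\int_1^\infty T_{\rho k}(t)\rho^{\beta-2}\,d\rho .
\]
This function is odd, and $\Theta_k'(t)=\max\{1,|t|/k\}^{\beta-1}$.

Let $Y=(Y_1,\dots,Y_\ell):\R^n\to\R^\ell$ be measurable. We associate with $Y$ the functions
\[
U_k=(\Theta_k(Y_1),\dots,\Theta_k(Y_\ell)),\qquad Z_k=1+|U_k|/k,
\]
\[
\omega_k(\xi,r)=\left(r^{sp-n}\iint_{B(\xi,r)\times B(\xi,r)}|\delta U_k|^p\Big(\frac{|x-y|}r\Big)^\gamma d\kappa\right)^{1/p}.
\]
The formula for $\Theta_k'$ shows that $Z_k$ is comparable to $(1+|Y|/k)^\beta$ and that
\begin{equation}\label{eqn:pointwise}
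\begin{gathered}
|U_k|\le Ck^{1-\beta}|Y|^\beta,\qquad |Y|^q\le Ck^qZ_k^{pb},\\
|\delta Y|^q\le C|\delta U_k|^q\max\{Z_k(x),Z_k(y)\}^b .
\end{gathered}
\end{equation}
Since $\beta+1/p<1$, Minkowski's inequality gives, for every open set $N$,
\begin{equation}\label{eqn:U-energy}
[U_k]_N^p\le Ck\sum_{i=1}^\ell\sup_{l\ge k}l^{-1}[T_lY_i]_N^p .
\end{equation}
Moreover, $\sum_{r>|x-y|/2}(|x-y|/r)^\gamma\le C$, and hence Tonelli's theorem yields
\begin{equation}\label{eqn:scales}
\sum_r r^{-sp}\int_{\{\xi:\,B(\xi,r)\subset N\}}\omega_k(\xi,r)^p\,d\xi\le C[U_k]_N^p .
\end{equation}

\begin{lemma}\label{lem:holder}
Let $B=B(\xi,r)$ and $S=\{Z_k>t\}$, where $t\ge0$. Then
\begin{equation}\label{eqn:holder}
\iint_{B\times(B\cap S)}|\delta Y|^q\Big(\frac{|x-y|}r\Big)^ad\kappa
\le Cr^{n-sp}\omega_k(\xi,r)^q\left(\fint_B\one_SZ_k^{pb}\,dx\right)^{1/p},
\end{equation}
where $C$ depends only on $n,s,p,\ell$ and the fixed exponents.
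\end{lemma}
\begin{proof}
By \eqref{eqn:pointwise} and H\"older's inequality, the left-hand side is at most
\[
C\big(r^{n-sp}\omega_k(\xi,r)^p\big)^{1/p'}
\left(\iint_{B\times(B\cap S)}\max\{Z_k(x),Z_k(y)\}^{pb}\Big(\frac{|x-y|}r\Big)^{ap-\gamma q}d\kappa\right)^{1/p}.
\]
The maximum is attained at a point of $S$. Since $ap-\gamma q>sp$, the last integral is at most $Cr^{-sp}\int_{B\cap S}Z_k^{pb}\,dx$.
\end{proof}

\begin{lemma}\label{lem:integrability}
\textup{(i)} Let $B$ be a ball, and suppose that $[T_ku]_B^p\le Mk$ for $k\ge1$. Suppose also that $\int_B|u|^q\,dx\le M$, or that $u$ vanishes on a subset of $B$ of measure $|B|/2$. Then
\begin{equation}\label{eqn:integrability}
\int_B|u|^{\beta p\chi}\,dx+\iint_{B\times B}|\delta u|^q|x-y|^a\,d\kappa\le C(M,B).
\end{equation}

\textup{(ii)} Let $Y^j:\R^n\to\R^\ell$ be functions whose components satisfy \eqref{eqn:integrability} on every ball, uniformly in $j$, and let $|Y^j|^q$ be uniformly integrable with respect to $m$. If $|\Psi_j|\le C|\delta Y^j|^q$ and $\Psi_j\to\Psi$ locally in measure on $\R^n\times\R^n$, then $\iint|\Psi_j-\Psi||\delta\varphi|\,d\kappa\to0$ for every $\varphi\in C_c^\infty(\R^n)$.
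\end{lemma}
\begin{proof}
(i) Take $Y=u$ and $k=1$. By \eqref{eqn:sobolev} and \eqref{eqn:U-energy}, $U_1-(U_1)_B$ is bounded in $L^{p\chi}(B)$. Either additional hypothesis bounds $(U_1)_B$; for the first, use $|U_1|\le C|u|^\beta$ and $\beta<q$. Thus $Z_1$ is bounded in $L^{p\chi}(B)$, and \eqref{eqn:holder} with $t=0$ completes the proof.

(ii) For $0<\vartheta<1$, the integral of $|\Psi_j||\delta\varphi|\,d\kappa$ over $\{|x-y|<\vartheta\}$ is at most $C\vartheta^{1-a}$. By Fatou's lemma the same holds for $\Psi$. On the remaining set, $|\delta\varphi|\,d\kappa\le C_\vartheta\,dm(x)\,dm(y)$, and Vitali's theorem applies.
\end{proof}

Since $\beta p\chi>q$, part (i) gives $\cT\subset L^q(\R^n)$. The splitting used in part (ii) shows that $\iint|\delta u|^q|\delta\varphi|\,d\kappa<\infty$ if $\varphi\in C_c^\infty(\Omega)$ and $u$ is a linear combination of functions in $\cT_{\loc}(\Omega)$. Thus $\cL u$ is a distribution in $\Omega$ for such $u$.

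\begin{lemma}\label{lem:cutoff}
If $u\in\cT_{\loc}(\Omega)$, $\zeta\in C_c^\infty(\Omega)$ and $0\le\zeta\le1$, then $\zeta^{p'}u\in\cT$.
\end{lemma}
\begin{proof}
Choose an open set $N\Subset\Omega$ containing $\spt\zeta$. If $2^{-j-1}<c\le2^{-j}$, then
\[
|T_k(cu(x))-T_k(cu(y))|\le2^{-j}|\delta T_{2^{j+1}k}u| .
\]
The function $t\mapsto T_k(t^{p'}u(y))$, $t\ge0$, has Lipschitz constant at most $p'k^{1/p}|u(y)|^{1/p'}$. Taking $c=\zeta(x)^{p'}$, we obtain
\[
[T_k(\zeta^{p'}u)]_N^p\le C\sum_{j\ge0}2^{-jp}[T_{2^{j+1}k}u]_N^p+Ck\int_N|u|^q\,dx\le Ck .
\]
The pairs outside $N\times N$ contribute at most $C\int_N|T_ku|^p\,dx\le Ck\int_N|u|^q\,dx$.
\end{proof}

\section{The nonlocal Kato inequality}

In this section $Y_1,\dots,Y_\ell\in\cT$ are fixed, and $D=|\delta Y|$. Constants may depend on $Y$, but not on $k$ unless this is stated. By \eqref{eqn:U-energy} and the boundedness of the support,
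\begin{equation}\label{eqn:U-global}
\|U_k\|_{L^p(\R^n)}^p+[U_k]^p\le Ck\qquad(k\ge1).
\end{equation}
Let $\cM$ be the centered Hardy--Littlewood maximal operator. The \emph{singular set}
\[
\Sigma=\{\xi\in\R^n:\cM(|Y|^\beta)(\xi)=\infty\}
\]
is a Borel set of Lebesgue measure zero.

\subsection{Test functions}
Set
\[
G_k=\{\cM|U_k|\le2k\},\qquad H_k=\min\{1,(2-k^{-1}\cM|U_k|)_+\}.
\]
The set $G_k$ is closed, and $H_k=0$ outside $G_k$. By \eqref{eqn:pointwise},
\begin{equation}\label{eqn:H-limit}
k^{-1}\cM|U_k|\to0\quad\text{and}\quad H_k\to1\qquad\text{on }\R^n\setminus\Sigma\text{ as }k\to\infty .
\end{equation}
We call $\psi\in W^{s,p}(\R^n)\cap L^\infty(\R^n)$ \emph{admissible} if it vanishes almost everywhere outside some $G_k$. We denote by $\psi_\epsilon$ the convolution of $\psi$ with a standard mollifier supported in $B(0,\epsilon)$, where $\epsilon$ is dyadic.

\begin{lemma}\label{lem:test}
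The following assertions hold.
\begin{enumerate}
\item[\textup{(i)}] $\sup_{k\ge1}\iint D^q|\delta H_k|\,d\kappa<\infty$.
\item[\textup{(ii)}] If $\psi$ is admissible, then $D^q\delta\psi\in L^1(\kappa)$ and $\iint D^q|\delta(\psi_\epsilon-\psi)|\,d\kappa\to0$ as $\epsilon\to0$.
\item[\textup{(iii)}] Let $\Omega$ be open, $f\in L^1(\Omega)$ and $|F|\le CD^q$. If the inequality
\begin{equation}\label{eqn:test}
\iint F\,\delta\psi\,d\kappa\le\int_\Omega f\psi\,dx
\end{equation}
holds for all nonnegative $\psi\in C_c^\infty(\Omega)$, then it holds for every admissible $\psi$ such that $0\le\psi\le\psi_0$ for some $\psi_0\in W^{s,p}_0(\Omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $S=\{|U_k|>4k\}=\{Z_k>5\}$ and $V=k^qZ_k^{pb}\one_S$. Note that $|S\cap G_k|=0$. By \eqref{eqn:pointwise},
\begin{equation}\label{eqn:two-cases}
D\le C|\delta U_k|\quad\text{if }x,y\notin S,\qquad
D^q\le C(V(x)+V(y))\quad\text{otherwise}.
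\end{equation}
Let $\xi\in G_k$, $B=B(\xi,r)$ and $X=|U_k-(U_k)_B|/k$. Then $\fint_BX\,dx\le4$, and $Z_k\le3X$ on $S$. Since $pb=p+1/\chi'$, H\"older's inequality and \eqref{eqn:sobolev} give
\[
\fint_B\one_SZ_k^{pb}\,dx\le C\Big(\fint_BX^{p\chi}\,dx\Big)^{1/\chi}\Big(\fint_BX\,dx\Big)^{1/\chi'}
\le Ck^{-p}\omega_k(\xi,r)^p .
\]
Combining this with \eqref{eqn:holder}, we find that
\begin{equation}\label{eqn:high}
\fint_BV\,dx+r^{sp-n}\iint_{B\times(B\cap S)}D^q\Big(\frac{|x-y|}r\Big)^ad\kappa\le\frac Ck\,\omega_k(\xi,r)^p .
\end{equation}
Write $b_r=k^{-1}r^{-sp}\int_{\R^n}\omega_k(\xi,r)^p\,d\xi$. By \eqref{eqn:scales} and \eqref{eqn:U-global}, $\sum_rb_r\le C$. Consequently the function $J(\xi)=\int V(y)|\xi-y|^{-n-sp}\,dy$ satisfies
\begin{equation}\label{eqn:J}
\iint_{G_k\times S}D^q\,d\kappa\le C\int_{G_k}J\,d\xi\le C\sum_rb_r\le C .
\end{equation}
If $\psi$ vanishes outside $G_k$, then \eqref{eqn:two-cases} and \eqref{eqn:J} imply
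\begin{equation}\label{eqn:pairing}
\iint D^q|\delta\psi|\,d\kappa\le Ck^{1/p'}[\psi]+C\|\psi\|_\infty .
\end{equation}

(i) As in \cite{Kinnunen}, the inequality $|\cM f(\cdot+z)-\cM f|\le\cM(f(\cdot+z)-f)$ and the maximal theorem give $[\cM f]\le C[f]$ for $f\in W^{s,p}(\R^n)$. Hence $[H_k]\le Ck^{-1}[U_k]\le Ck^{-1/p'}$, and \eqref{eqn:pairing} applies.

(ii) Integrability follows from \eqref{eqn:pairing}. In the rest of the proof $k$ and $\psi$ are fixed, and constants may depend on them. The pairs with $x,y\notin S$ contribute at most $C[\psi_\epsilon-\psi]$, which tends to zero.

Consider the pairs that have a point in $S$ and satisfy $|x-y|\le4\epsilon$. The integral of $D^q|\delta\psi|$ over these pairs tends to zero by dominated convergence. Moreover,
\[
|\delta\psi_\epsilon(x,y)|\le C\frac{|x-y|}{\epsilon^{n+1}}\,\big|\{\xi\in G_k:x,y\in B(\xi,8\epsilon)\}\big| .
\]
By Tonelli's theorem and \eqref{eqn:high}, the integral of $D^q|\delta\psi_\epsilon|$ over these pairs is at most $Cb_{8\epsilon}$, which also tends to zero.

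The remaining pairs have a point in $S$ and satisfy $|x-y|>4\epsilon$. By \eqref{eqn:two-cases} and $V\psi=0$, they contribute at most
\[
C\epsilon^{-sp}\int V|\psi_\epsilon|\,dx
+C\int|\psi_\epsilon-\psi|(x)\left(\int_{|x-y|>4\epsilon}\frac{V(y)\,dy}{|x-y|^{n+sp}}\right)dx .
\]
The first term is at most $Cb_\epsilon$ by \eqref{eqn:high}. In the second, the inner integral is at most $CJ(\xi)$ whenever $|\xi-x|\le\epsilon$. The integrand is therefore bounded by $C(|\psi|J)_\epsilon+|\psi|J$, which converges in $L^1(\R^n)$ by \eqref{eqn:J}. The integrand tends to zero almost everywhere on $G_k$, where $J$ is finite, and on the open set $\R^n\setminus G_k$, where $\psi_\epsilon(x)=0$ for small $\epsilon$. The generalized dominated convergence theorem proves (ii).

(iii) If $\psi$ has compact support in $\Omega$, the claim follows from (ii). In general, take $\varphi_j\in C_c^\infty(\Omega)$ converging to $\psi_0$ in $W^{s,p}(\R^n)$ and almost everywhere. The functions $\psi^j=\min\{\psi,(\varphi_j)_+\}$ are admissible and have compact support in $\Omega$. They are bounded in $W^{s,p}(\R^n)$ and converge to $\psi$ almost everywhere, so $\delta\psi^j\rightharpoonup\delta\psi$ in $L^p(\kappa)$. On the pairs with $x,y\notin S$ we have $F\in L^{p'}(\kappa)$. On the other pairs we use \eqref{eqn:J} and dominated convergence. Thus \eqref{eqn:test} passes to the limit.
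\end{proof}

\subsection{Measures on the singular set}
The total flux at scale $r$ around $\xi$ is measured by
\[
A(\xi,r)=\iint_{B(\xi,r)\times\R^n}D^q\min\Big\{\frac{|x-y|}r,1\Big\}^ad\kappa .
\]
It is finite by Lemma \ref{lem:integrability}, and $A(\xi,r/2)\le2A(\xi,r)$. A measure on $\Sigma$ that is small compared with $A$ at all small scales has small total mass.

\begin{lemma}\label{lem:singular}
Let $\nu$ be a finite nonnegative Radon measure carried by a compact set $E\subset\Sigma$. Suppose that there are $\tau,r_0>0$ such that
\begin{equation}\label{eqn:small-density}
\nu(B(\xi,r/4))\le\tau A(\xi,r)
\end{equation}
for all $\xi\in E$ and all dyadic $r\le r_0$. Then
\[
\nu(E)\le C\tau\sum_{i=1}^\ell\conc(Y_i,E),
\]
where $C$ is independent of $\nu$, $E$, $\tau$ and $r_0$.
\end{lemma}
\begin{proof}
If $sp>n$, then $\|T_kY_i\|_\infty\le Ck^{1/p}<k$ for large $k$. Thus $Y$ is bounded and $\Sigma$ is empty. Assume that $sp\le n$. Fix an open set $N\supset E$ and $R_0>0$ with $\{\dist(\cdot,E)<2R_0\}\subset N$. We may decrease $r_0$ freely, and we take it dyadic with $r_0\le R_0/2$. Fix $\alpha\in(sp,spp')$ and put
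\[
\omega_k^*(\xi,r)=\sum_{i\ge0}\omega_k(\xi,2^ir),\qquad
e_k(\xi,r)^p=\sum_{i\ge0}2^{-i\alpha}\omega_k(\xi,2^ir)^p .
\]

Since $\gamma<sp$, \eqref{eqn:U-global} gives $\omega_k(\xi,R)^p\le CkR^{sp-n-\gamma}$. Hence $\omega_k^*(\xi,r_0)\le C(r_0)k^{1/p}$. The means of $|U_k|$ on large balls tend to zero, so telescoping and \eqref{eqn:sobolev} give
\begin{equation}\label{eqn:telescope}
\fint_{B(\xi,r)}|U_k|\,dx\le C\omega_k^*(\xi,r).
\end{equation}
Let $\xi\in E$. As $\xi\in\Sigma$, it follows that $\omega_k^*(\xi,r)\to\infty$ when $r\to0$. For $k$ large, independently of $\xi$, there is therefore a smallest dyadic radius $r_\xi\le r_0$ with $\omega_k^*(\xi,r_\xi)\le k$. From $\omega_k(\xi,r/2)\le C\omega_k(\xi,r)$ we get $k<\omega_k^*(\xi,r_\xi/2)\le C\omega_k^*(\xi,r_\xi)$. The radii larger than $r_0$ contribute $O(k^{1/p})$ to this sum. Thus, for large $k$,
\begin{equation}\label{eqn:climb}
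k\le C\sum_{r_\xi\le r\le r_0}e_k(\xi,r),
\end{equation}
with $C$ independent of $r_0$.

We next estimate $A$ at these scales. Write $B_R=B(\xi,R)$. For dyadic $R\ge r_\xi$, \eqref{eqn:sobolev} and \eqref{eqn:telescope} give $\fint_{B_R}Z_k^{pb}\,dx\le C$. By \eqref{eqn:holder} with $t=0$,
\[
\fint_{B_R}\fint_{B_R}D^q\,dx\,dy
\le CR^{sp-n}\iint_{B_R\times B_R}D^q\Big(\frac{|x-y|}R\Big)^ad\kappa\le C\omega_k(\xi,R)^q .
\]
Let $r\ge r_\xi$ be dyadic. Averaging the inequality $D(x_0,x_i)^q\le i^q\sum_{j=1}^iD(x_{j-1},x_j)^q$ over $x_j\in B_{2^jr}$, $0\le j\le i$, we obtain
\[
\fint_{B_r}\fint_{B_{2^ir}}D^q\,dx\,dy\le Ci^q\sum_{j=1}^i\omega_k(\xi,2^jr)^q\le Ci^p2^{i\alpha/p'}e_k(\xi,r)^q .
\]
Split the $y$-integral defining $A(\xi,r)$ into $B_{2r}$ and dyadic annuli. Since $\alpha/p'<sp$,
\begin{equation}\label{eqn:A-e}
A(\xi,r)\le Cr^{n-sp}e_k(\xi,r)^q\sum_{i\ge1}i^p2^{-i(sp-\alpha/p')}\le Cr^{n-sp}e_k(\xi,r)^q .
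\end{equation}

For $\xi\in\spt\nu$, write $e_k=e_k^p/e_k^q$ in \eqref{eqn:climb} and use \eqref{eqn:small-density} and \eqref{eqn:A-e}. This gives
\begin{equation}\label{eqn:wolff}
k\le C\tau\sum_{r\le r_0}\frac{r^{n-sp}e_k(\xi,r)^p}{\nu(B(\xi,r/4))}
\le C\tau\sum_{r\le r_0}\frac{r^{-sp}}{\nu(B(\xi,r/4))}\int_{B(\xi,r/8)}e_k(x,2r)^p\,dx,
\end{equation}
because $e_k(\xi,r)\le Ce_k(x,2r)$ for $|x-\xi|<r/8$. For such $x$ and $\xi$ we also have $B(x,r/8)\subset B(\xi,r/4)$, and so
\[
\int_{B(x,r/8)}\frac{d\nu(\xi)}{\nu(B(\xi,r/4))}\le1 .
\]
Integrating \eqref{eqn:wolff} with respect to $\nu$ and inserting the definition of $e_k$, we find
\[
\begin{aligned}
k\nu(E)&\le C\tau\sum_R\min\{1,r_0/R\}^{\alpha-sp}R^{-sp}\int_{\{\dist(\cdot,E)<R_0\}}\omega_k(x,R)^p\,dx\\
&\le C\tau\big([U_k]_N^p+(r_0/R_0)^{\alpha-sp}[U_k]^p\big).
\end{aligned}
\]
Here \eqref{eqn:scales} was used on $N$ for $R\le R_0$, and on $\R^n$ for $R>R_0$. Divide by $k$ and let $k\to\infty$, using \eqref{eqn:U-energy} and \eqref{eqn:U-global}. Then let $r_0\to0$ and take the infimum over $N$.
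\end{proof}

\subsection{The Kato inequality}
For two functions $u$ and $v$, we use from now on the notation
\begin{equation}\label{eqn:wFg}
w=u-v,\qquad F=\Phi(\delta u)-\Phi(\delta v),\qquad g=T_1(w_+).
\end{equation}
Strict monotonicity shows that
\begin{equation}\label{eqn:sign}
F\,\delta g\ge0,\quad\text{with equality only where }\delta g=0 .
\end{equation}
In this subsection $u$ and $v$ are linear combinations of $Y_1,\dots,Y_\ell$. Thus $|\delta u|+|\delta v|\le CD$ and $|F|\le CD^q$.

\begin{proposition}\label{prop:kato}
Let $\Omega,O\subset\R^n$ be open, and let $f\in L^1(\Omega)$ be extended by zero. Assume the following.
\begin{enumerate}
\item[\textup{(a)}] $\cL u-\cL v\le f$ in $\Omega$.
\item[\textup{(b)}] For each $\varphi\in C_c^\infty(O)$ there is $\psi_0\in W^{s,p}_0(\Omega)$ with $|\varphi|g\le\psi_0$.
\item[\textup{(c)}] Either \eqref{eqn:density} holds at every $\xi\in O\cap\partial\Omega$, or $\conc(Y_i,E)=0$ for all $i$ and all compact sets $E\subset O\cap\partial\Omega$.
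\end{enumerate}
Then, for every nonnegative $\varphi\in C_c^\infty(O)$, we have $F\delta(g\varphi)\in L^1(\kappa)$ and
\begin{equation}\label{eqn:kato}
\iint F\,\delta(g\varphi)\,d\kappa\le\int fg\varphi\,dx .
\end{equation}
\end{proposition}

The next lemma contains the nonlocal mechanism. It bounds the flux inside a level set of $w$ by the flux between that set and its complement.

\begin{lemma}\label{lem:crossing}
Let $B=B(\xi,r)$, $t\in\R$ and $\varrho>0$. Let $P$ be one of the sets $\{w>t\}$ and $\{w\le t\}$, and suppose that $|B\setminus P|\ge\varrho|B|$. For every $\tau>0$,
\[
\iint_{B\times\R^n}|F|\,\av{\one_P}\min\Big\{\frac{|x-y|}r,1\Big\}\,d\kappa
\le\tau A(\xi,r)+C(\tau,\varrho)\iint_{B\times\R^n}|F||\delta\one_P|\,d\kappa,
\]
where $C(\tau,\varrho)$ is independent of $\xi$, $r$ and $t$.
\end{lemma}
\begin{proof}
Write $A=A(\xi,r)$, and let $Q$ be the last integral. The pairs with exactly one point in $P$ contribute at most $Q$ to the left-hand side. For $0<\vartheta<1$, the pairs with $|x-y|<\vartheta r$ contribute at most $C\vartheta^{1-a}A$. If $x,y\in P$, then $|\delta w|\le\max\{|w(x)-t|,|w(y)-t|\}$. By \eqref{eqn:continuous}, the remaining pairs contribute at most
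\begin{equation}\label{eqn:crossing1}
\tau_1A+C(\tau_1,\vartheta)\,I,\qquad I=r^n\int_P\frac{|w(y)-t|^q}{(r+|y-\xi|)^{n+sp}}\,dy,
\end{equation}
for any $\tau_1>0$.

If $x\in B\setminus P$ and $y\in P$, then $t$ lies between $w(x)$ and $w(y)$, so $|w(y)-t|\le|\delta w|$. Moreover,
\[
(r+|y-\xi|)^{-n-sp}\le\min\{|x-y|/r,1\}^a|x-y|^{-n-sp}.
\]
Averaging over $x\in B\setminus P$ and using \eqref{eqn:monotone}, we obtain, for any $\tau_2>0$,
\[
I\le\frac C\varrho\iint_{(B\setminus P)\times P}|\delta w|^q\min\Big\{\frac{|x-y|}r,1\Big\}^ad\kappa
\le\frac1\varrho\big(\tau_2A+C(\tau_2)Q\big).
\]
Insert this in \eqref{eqn:crossing1}, and choose first $\vartheta$ and $\tau_1$, and then $\tau_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kato}]
We first show that the difference of the two sides of \eqref{eqn:kato} is a measure. Let $0\le\varphi\in C_c^\infty(O)$. Almost everywhere on $G_k$ we have $|Y|\le Ck$, so $w$ agrees there with a linear combination of the functions $T_{Ck}Y_i\in W^{s,p}(\R^n)$. Hence $g\varphi H_k$ is admissible. By (a), (b) and Lemma \ref{lem:test}(iii),
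\begin{equation}\label{eqn:cut-kato}
\iint F\,\delta(g\varphi H_k)\,d\kappa\le\int fg\varphi H_k\,dx .
\end{equation}
The product rule and Lemma \ref{lem:test}(i) give
\[
\iint\av{\varphi H_k}\,F\delta g\,d\kappa\le\int|f|\varphi\,dx+C\iint D^q\big(\|\varphi\|_\infty|\delta H_k|+|\delta\varphi|\big)\,d\kappa\le C(\varphi).
\]
By \eqref{eqn:H-limit}, \eqref{eqn:sign} and Fatou's lemma, the absolutely continuous measure
\[
d\lambda(x)=\left(|f(x)|+\int_{\R^n}\frac{F\,\delta g}{|x-y|^{n+sp}}\,dy\right)dx
\]
is locally finite on $O$. We can therefore define, for all $\varphi\in C_c^\infty(O)$,
\begin{equation}\label{eqn:sigma}
\begin{aligned}
\sigma(\varphi)&=\iint F\,\delta(g\varphi)\,d\kappa-\int fg\varphi\,dx\\
&=\iint\av\varphi\,F\delta g\,d\kappa+\iint\av g\,F\delta\varphi\,d\kappa-\int fg\varphi\,dx,
\end{aligned}
\end{equation}
and all the integrals converge absolutely. In \eqref{eqn:cut-kato}, write $\delta(g\varphi H_k)=\av{H_k}\,\delta(g\varphi)+\av{g\varphi}\,\delta H_k$ and let $k\to\infty$. Lemma \ref{lem:test}(i) gives $\sigma(\varphi)\le C\|\varphi\|_\infty$ for $\varphi\ge0$. For general $\varphi$, apply this bound to $\|\varphi\|_\infty\zeta\pm\varphi$, where $\zeta$ is a cutoff equal to one on $\spt\varphi$. It follows that $\sigma=\sigma^+-\sigma^-$ is a signed Radon measure on $O$. We have to prove that $\sigma^+=0$.

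We next show that
\begin{equation}\label{eqn:carried}
\sigma^+(O\setminus\Sigma)=0 .
\end{equation}
Fix $k$. Along a sequence $\epsilon\to0$, the functions $(H_k)_\epsilon$ converge weakly-$*$ in $L^\infty(|\sigma|)$ to some $H_k^*\ge0$. Let $0\le\varphi\in C_c^\infty(O)$, and let $\psi=\varphi H_k$, which is admissible. Since $\psi_\epsilon-\varphi(H_k)_\epsilon\to0$ uniformly, $\sigma(\psi_\epsilon)\to\int\varphi H_k^*\,d\sigma$. On the other hand, \eqref{eqn:sigma}, Lemma \ref{lem:test}(ii), dominated convergence and \eqref{eqn:cut-kato} give
\[
\sigma(\psi_\epsilon)\to\iint F\,\delta(g\psi)\,d\kappa-\int fg\psi\,dx\le0 .
\]
Thus $H_k^*\sigma\le0$, that is, $H_k^*=0$ almost everywhere with respect to $\sigma^+$. We claim that, for all $\xi$ and $\epsilon$,
\begin{equation}\label{eqn:H-lower}
(H_k)_\epsilon(\xi)\ge1-Ck^{-1}\cM|U_k|(\xi).
\end{equation}
We may assume that $2^n\cM|U_k|(\xi)\le k$. If $y\in B(\xi,\epsilon)$, the means of $|U_k|$ on the balls $B(y,R)$ with $R\ge\epsilon$ are then at most $k$. The weak type $(1,1)$ inequality gives
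\[
|B(\xi,\epsilon)\cap\{H_k<1\}|\le\frac Ck\int_{B(\xi,2\epsilon)}|U_k|\,dx,
\]
and \eqref{eqn:H-lower} follows. The same lower bound holds for $H_k^*$. Hence $\sigma^+$ vanishes on $\{C\cM|U_k|<k\}$. Taking the union over $k\in\mathbb N$ and using \eqref{eqn:H-limit} proves \eqref{eqn:carried}.

By \eqref{eqn:carried}, the measures $\sigma^+$ and $\lambda+\sigma^-$ are mutually singular. The Besicovitch differentiation theorem gives, for $\sigma^+$-almost every $\xi$,
\begin{equation}\label{eqn:differentiation}
(\lambda+\sigma^-)(B(\xi,r))=o\big(\sigma^+(B(\xi,r))\big)\qquad(r\to0).
\end{equation}
Fix such a point. For a small ball $B=B(\xi,r)$, let $\eta\in C_c^\infty(B)$ be radially nonincreasing, with $\eta=1$ on $B(\xi,r/2)$ and $|\nabla\eta|\le C/r$. By \eqref{eqn:sigma},
\[
\int\eta\,d\sigma^+\le\int\eta\,d(\lambda+\sigma^-)+CA(\xi,r).
\]
The superlevel sets of $\eta$ are balls centered at $\xi$. For small $r$, \eqref{eqn:differentiation} therefore allows us to absorb the first term on the right, and
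\begin{equation}\label{eqn:big-O}
\sigma^+(B(\xi,r/2))\le CA(\xi,r).
\end{equation}

Let $O_1$ be the set of points of $O$ that belong to $\Omega$ or satisfy \eqref{eqn:density}. We improve \eqref{eqn:big-O} when $\xi\in O_1$. If $\xi\in\Omega$, take $r$ so small that $B\subset\Omega$, and let $t_0$ be a median of $w$ on $B$. If $\xi\notin\Omega$, let $t_0=0$, and note that $w\le0$ almost everywhere on $B\setminus\Omega$ by (b). For $0<t<1$, put
\[
P_t=\{w>t\}\quad\text{if }t\ge t_0,\qquad P_t=\{w\le t\}\quad\text{if }t<t_0 .
\]
In both cases $|B\setminus P_t|\ge\varrho|B|$, with $\varrho>0$ independent of $t$ and of small $r$. With $c=T_1((t_0)_+)$, we have
\begin{equation}\label{eqn:layers}
|g-c|\le\int_0^1\one_{P_t}\,dt,\qquad|\delta g|=\int_0^1|\delta\one_{P_t}|\,dt .
\end{equation}
Moreover, $c\,(\iint F\delta\eta\,d\kappa-\int f\eta\,dx)\le0$. This follows from (a) in the first case, and from $c=0$ in the second. Subtracting this quantity in \eqref{eqn:sigma} gives
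\[
\sigma(\eta)\le\lambda(B)+\iint(\av g-c)F\,\delta\eta\,d\kappa .
\]
Apply Lemma \ref{lem:crossing} to each $P_t$ and integrate in $t$, using \eqref{eqn:layers}. For every $\tau>0$, we obtain
\[
\sigma^+(B(\xi,r/2))\le\tau A(\xi,r)+C(\tau,\varrho)(\lambda+\sigma^-)(B(\xi,r)).
\]
By \eqref{eqn:differentiation} and \eqref{eqn:big-O}, the last term is $o(A(\xi,2r))$. Since $\tau$ is arbitrary,
\begin{equation}\label{eqn:little-o}
\sigma^+(B(\xi,r/4))=o(A(\xi,r))\qquad(r\to0)
\end{equation}
for $\sigma^+$-almost every $\xi\in O_1$.

Fix $\tau>0$. Let $E_j$ be the Borel set of all $\xi\in O_1\cap\Sigma$ such that $\sigma^+(O\cap B(\xi,r/4))\le\tau A(\xi,r)$ for all dyadic $r\le2^{-j}$. By \eqref{eqn:carried} and \eqref{eqn:little-o}, these sets increase to $O_1$ up to a $\sigma^+$-null set. Apply Lemma \ref{lem:singular} to the restriction of $\sigma^+$ to a compact subset of $E_j$. Inner regularity gives
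\[
\sigma^+(O_1)\le C\tau\sum_{i=1}^\ell\sup_{k\ge1}k^{-1}[T_kY_i]^p .
\]
Letting $\tau\to0$, we conclude that $\sigma^+(O_1)=0$.

Finally, $O\setminus O_1\subset\partial\Omega$. Under the first alternative in (c), this set is empty. Under the second, repeat the preceding argument on $O\setminus O_1$, using \eqref{eqn:big-O} in place of \eqref{eqn:little-o}. Now $\tau$ is a fixed constant, but the concentrations in Lemma \ref{lem:singular} vanish. Hence $\sigma^+=0$.
\end{proof}

\section{The Dirichlet problem}

In this section $\Omega$ is bounded and open. An \emph{exterior datum} is a function $h\in W^{s,p}_{\loc}(\R^n)\cap L^q(m)$. Convergence of exterior data means convergence in $L^q(m)$ and in $W^{s,p}(B)$ for every ball $B$.

\begin{definition}\label{def:solution}
A function $u$ is a \emph{solution} of \eqref{eqn:DP} if $u-h\in\cT_0(\Omega)$, the equation $\cL u=\mu$ holds in $\Omega$ in the sense of distributions, and
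\begin{equation}\label{eqn:no-concentration}
\conc(u-h,\partial\Omega)=0 .
\end{equation}
\end{definition}

\subsection{Comparison}
In the following theorem, $\cL u$ and $\cL v$ need not be measures.

\begin{theorem}\label{thm:comparison}
Let $h_1,h_2$ be exterior data with $(h_1-h_2)_+\in W^{s,p}_0(\Omega)$, and let $u-h_1$ and $v-h_2$ belong to $\cT_0(\Omega)$. Assume that \eqref{eqn:density} holds at every point of $\partial\Omega$, or that $\conc(u-h_1,\partial\Omega)=\conc(v-h_2,\partial\Omega)=0$. If $\cL u\le\cL v$ in $\Omega$, then $u\le v$ almost everywhere.
\end{theorem}
\begin{proof}
Choose $0\le\zeta\in C_c^\infty(\R^n)$ equal to one near $\av\Omega$, and put
\[
Y=(u-h_1,\ v-h_2,\ \zeta h_1,\ \zeta h_2),\qquad\tilde u=Y_1+Y_3,\qquad\tilde v=Y_2+Y_4 .
\]
The functions $Y_3,Y_4\in W^{s,p}(\R^n)$ belong to $\cT$ and have zero concentration on every compact set. By \eqref{eqn:far}, $\cL\tilde u-\cL\tilde v\le f:=f_u-f_v$ in $\Omega$. The function $g$ in \eqref{eqn:wFg} is the same for $(u,v)$ and for $(\tilde u,\tilde v)$, and
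\[
g\le|T_1Y_1|+|T_1Y_2|+(h_1-h_2)_+\in W^{s,p}_0(\Omega).
\]
Apply Proposition \ref{prop:kato} to $\tilde u$ and $\tilde v$, with $O=\R^n$ and $\varphi=\zeta$. Subtracting \eqref{eqn:far} with $\psi=g$, we obtain $\iint F\delta g\,d\kappa\le0$. By \eqref{eqn:sign}, $g$ is constant. It vanishes outside $\Omega$, so $g=0$.
\end{proof}

\subsection{Solvability and stability}
A sequence of measures $\mu_j$ on $\Omega$ is \emph{tight} if, for every $\epsilon>0$, there is a compact set $E\subset\Omega$ with $\sup_j|\mu_j|(\Omega\setminus E)\le\epsilon$.

\begin{theorem}\label{thm:main}
For every finite signed Radon measure $\mu$ on $\Omega$ and every exterior datum $h$, problem \eqref{eqn:DP} has exactly one solution $u[\mu,h]$. It has the following properties.
\begin{enumerate}
\item[\textup{(i)}] If $\mu_1\le\mu_2$ and $(h_1-h_2)_+\in W^{s,p}_0(\Omega)$, then $u[\mu_1,h_1]\le u[\mu_2,h_2]$.
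\item[\textup{(ii)}] Suppose that $h_j\to h$, that $\sup_j|\mu_j|(\Omega)<\infty$, and that $\mu_j\to\mu$ as distributions in $\Omega$. If $(\mu_j)$ is tight, then $u[\mu_j,h_j]\to u[\mu,h]$ in measure on $\Omega$.
\item[\textup{(iii)}] If $u=u[\mu_1,h]$ and $v=u[\mu_2,h]$, then, for all $k>0$,
\[
\iint(\Phi(\delta u)-\Phi(\delta v))\,\delta T_k(u-v)\,d\kappa\le k\,|\mu_1-\mu_2|(\Omega).
\]
\end{enumerate}
If \eqref{eqn:density} holds at every point of $\partial\Omega$, then \eqref{eqn:no-concentration} follows from the other conditions in Definition \ref{def:solution}, and tightness can be omitted in \textup{(ii)}.
\end{theorem}
\begin{proof}
Uniqueness and (i) follow from Theorem \ref{thm:comparison}. For existence we use the approximation method of \cite{BG,KMS}. By H\"older's inequality on a large ball and a direct estimate outside it, there is a smallest constant $C_h<\infty$ such that
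\[
\iint|\delta h|^q|\delta\psi|\,d\kappa\le C_h[\psi]\qquad(\psi\in W^{s,p}_0(\Omega)).
\]
It is bounded along convergent sequences of exterior data. For $t,t'\in\R$ and $0\le\theta\le1$, \eqref{eqn:growth} gives
\begin{equation}\label{eqn:coercive}
\Phi(x,y,t+t')\,\theta t\ge C^{-1}|\theta t|^p-C|t'|^q|\theta t| ;
\end{equation}
to see this, consider separately $|t|\ge2|t'|$ and $|t|<2|t'|$.

Suppose first that $\mu\in L^\infty(\Omega)$. The map $z\mapsto\cL(z+h)$ from $W^{s,p}_0(\Omega)$ to its dual is monotone, hemicontinuous and, by \eqref{eqn:coercive}, coercive. The Browder--Minty theorem gives $z\in W^{s,p}_0(\Omega)$ such that $u=z+h$ solves $\cL u=\mu$. Testing with $T_kz$ and using \eqref{eqn:coercive}, we obtain
\begin{equation}\label{eqn:E1}
[T_kz]^p\le C\big(k|\mu|(\Omega)+C_h^{p'}\big)\qquad(k>0).
\end{equation}
Let $\varphi\in C_c^\infty(\R^n)$ and $0\le\varphi\le1$. Testing with $\varphi T_kz$ gives
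\begin{equation}\label{eqn:E2}
\begin{aligned}
\iint\av\varphi\,|\delta T_kz|^p\,d\kappa\le{}&Ck\int_\Omega\varphi\,d|\mu|+CC_h\big(k|\mu|(\Omega)+C_h^{p'}\big)^{1/p}\\
&+C\iint|\delta u|^q\,\av{|T_kz|}\,|\delta\varphi|\,d\kappa .
\end{aligned}
\end{equation}
In both estimates $C$ depends only on $p$ and $\Lambda$.

Now let $\mu_j$ and $h_j$ converge as in (ii), without assuming tightness. Let $u_j=z_j+h_j$, with $z_j\in\cT_0(\Omega)$, satisfy $\cL u_j=\mu_j$ and the estimates \eqref{eqn:E1} and \eqref{eqn:E2} for these data. By Lemma \ref{lem:integrability}(i), the sequence $(z_j)$ is bounded in $L^{\beta p\chi}(\R^n)$. By the Rellich theorem, each sequence $(T_kz_j)_j$ is precompact in $L^p(\R^n)$. Along a subsequence, therefore, $z_j\to z$ and $h_j\to h$ almost everywhere, and $z\in\cT_0(\Omega)$ by weak compactness. Put $u=z+h$. Lemma \ref{lem:integrability}(ii), applied to $Y^j=(z_j,h_j)$, shows that $\cL u=\mu$ and that the last integral in \eqref{eqn:E2} converges. By Fatou's lemma, for $k\ge1$,
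\[
\frac1k\iint\av\varphi\,|\delta T_kz|^p\,d\kappa
\le C\limsup_{j\to\infty}\int_\Omega\varphi\,d|\mu_j|+Ck^{-1/p'}+C\iint|\delta u|^q\,\frac{\av{|T_kz|}}k\,|\delta\varphi|\,d\kappa .
\]
The last two terms tend to zero as $k\to\infty$. If $(\mu_j)$ is tight, we can choose $\varphi=1$ near $\partial\Omega$ so that the first term is arbitrarily small. Thus \eqref{eqn:no-concentration} holds, and $u$ is a solution.

Given $\mu$ and $h$, take $h_j=h$, and let $\mu_j$ be the mollification at scale $2^{-j}$ of the restriction of $\mu$ to $\{\dist(\cdot,\partial\Omega)>2^{1-j}\}$. This sequence is tight, $|\mu_j|(\Omega)\le|\mu|(\Omega)$, and $\limsup_j\int\varphi\,d|\mu_j|\le\int\varphi\,d|\mu|$. The preceding argument gives existence and shows that $u[\mu,h]$ satisfies \eqref{eqn:E1} and \eqref{eqn:E2}. We can therefore apply that argument again, to $u_j=u[\mu_j,h_j]$ for any sequence as in (ii). Every subsequence has a further subsequence converging to a solution, and uniqueness proves (ii).

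For bounded densities, (iii) follows by testing with $T_k(u-v)$. The above approximation is linear in $\mu$ and does not increase total variation, so (ii) and Fatou's lemma give (iii) in general.

Finally, suppose that \eqref{eqn:density} holds on $\partial\Omega$. By Theorem \ref{thm:comparison}, every distributional solution with $u-h\in\cT_0(\Omega)$ equals $u[\mu,h]$. This applies in particular to the limits obtained above without tightness.
\end{proof}

If $p\ge2$ and \eqref{eqn:standard} holds, then (iii) gives $[T_k(u-v)]^p\le Ck|\mu_1-\mu_2|(\Omega)$.

Extend $\mu$ by zero outside $\Omega$. A SOLA in the sense of \cite{KMS} is, in particular, an almost everywhere limit of finite-energy weak solutions with smooth data $\mu_j$ and $h_j$. Here $h_j\to h$, $\mu_j\to\mu$ weakly in $\Omega$, and
\begin{equation}\label{eqn:sola}
\limsup_{j\to\infty}|\mu_j|(B)\le|\mu|(\av B)\quad\text{for every ball }B .
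\end{equation}
We understand the exterior condition for the approximations as $u_j-h_j\in W^{s,p}_0(\Omega)$.

\begin{corollary}\label{cor:sola}
Every SOLA of \eqref{eqn:DP} equals $u[\mu,h]$. For any approximating data as above, the whole sequence of weak solutions converges to $u[\mu,h]$ in measure on $\Omega$.
\end{corollary}
\begin{proof}
By \eqref{eqn:sola}, the masses $|\mu_j|(\Omega)$ are bounded. Cover $\{\dist(\cdot,\partial\Omega)\le\epsilon\}$ by finitely many balls of radius $\epsilon$, centered in this set, whose closures have bounded overlap. Then
\[
\limsup_{j\to\infty}|\mu_j|(\{\dist(\cdot,\partial\Omega)\le\epsilon\})\le C|\mu|(\{\dist(\cdot,\partial\Omega)\le2\epsilon\}).
\]
The right-hand side tends to zero with $\epsilon$, so $(\mu_j)$ is tight on $\Omega$. Finite-energy weak solutions satisfy Definition \ref{def:solution}, and Theorem \ref{thm:main}(ii) applies.
\end{proof}

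\begin{remark}\label{rem:sharp}
The linear growth in \eqref{eqn:class} cannot be replaced by any larger power of $k$, as the following nonlocal version of Serrin's example \cite{Serrin} shows. Let $n=1$, $p=2$ and $0<\epsilon<2s<1$. Put $\theta=2s-1-\epsilon\in(-1,0)$ and $u(x)=|x|^\theta\operatorname{sign}x$. Then
\[
c_1=\int_0^\infty\frac{1-y^\theta}{|1-y|^{1+2s}}\,dy=\int_0^1\frac{(1-y^\theta)(1-y^\epsilon)}{(1-y)^{1+2s}}\,dy<0,
\]
whereas $c_2=\int_0^\infty(1+y^\theta)(1+y)^{-1-2s}\,dy>0$. Let $\Phi(x,y,t)=t$ for $xy\ge0$ and $\Phi(x,y,t)=-(c_1/c_2)t$ for $xy<0$. The distribution $\cL u$ is supported at the origin and homogeneous of the noninteger degree $-1-\epsilon$. Hence $\cL u=0$ in $\R$. Since $2s<1$ and $2\theta<2s-1$, the seminorm $[T_1u]$ is finite, and scaling gives
\[
[T_ku]^2=k^{1+\epsilon/(1-2s+\epsilon)}[T_1u]^2 .
\]
Let $\Omega=(-1,1)$, and let $h$ be smooth and equal to $u$ for $|x|\ge1/2$. Then $T_k(u-h)\in W^{s,2}_0(\Omega)$, with energy of the same order, but $u$ differs from the finite-energy solution $u[0,h]$.
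\end{remark}

\begin{remark}\label{rem:puncture}
On a general open set, \eqref{eqn:no-concentration} cannot be omitted. Let $sp<n$ and $\Omega=B(0,1)\setminus\{0\}$. Points have zero capacity, so $W^{s,p}_0(\Omega)=W^{s,p}_0(B(0,1))$. The solution in $B(0,1)$ with $h=0$ and a Dirac mass at the origin is a nonzero element of $\cT_0(\Omega)$ satisfying $\cL u=0$ in $\Omega$.
\end{remark}

\section{Locally finite measures and entire solutions}

\subsection{Local comparison}
Let $\Omega\subset\R^n$ be any open set. The next theorem places no restriction on the data near $\partial\Omega$. In particular, they may be measures of infinite mass, as in \cite{Hara}.

\begin{theorem}\label{thm:local}
Let $u,v\in\cT_{\loc}(\Omega)$ satisfy $\cL u\le\cL v$ in $\Omega$. With the notation \eqref{eqn:wFg},
\begin{equation}\label{eqn:local-kato}
\iint F\,\delta(g\varphi)\,d\kappa\le0
\end{equation}
for all nonnegative $\varphi\in C_c^\infty(\Omega)$. If, for every $\epsilon>0$, we have $u\le v+\epsilon$ almost everywhere in $\R^n$ outside a compact subset of $\Omega$, then $u\le v$ almost everywhere.
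\end{theorem}
\begin{proof}
Choose open sets with $\spt\varphi\subset N_0\Subset N\Subset\Omega$, and a cutoff $\zeta\in C_c^\infty(\Omega)$ equal to one on $N$. By Lemma \ref{lem:cutoff}, $\tilde u=\zeta^{p'}u$ and $\tilde v=\zeta^{p'}v$ belong to $\cT$. By \eqref{eqn:far}, $\cL\tilde u-\cL\tilde v\le f_u-f_v$ in $N_0$. Apply Proposition \ref{prop:kato} to $Y=(\tilde u,\tilde v)$, with both open sets equal to $N_0$. Condition (b) is immediate and (c) is void. Subtracting \eqref{eqn:far} with $\psi=g\varphi$ gives \eqref{eqn:local-kato}.

For the second assertion, note that $v+\epsilon\in\cT_{\loc}(\Omega)$, since $T_k(v+\epsilon)=T_k(T_{k+\epsilon}v+\epsilon)$. Use \eqref{eqn:local-kato} for $u$ and $v+\epsilon$, with $\varphi=1$ on the given compact set. By \eqref{eqn:sign}, $u\le v+\epsilon$ almost everywhere. Let $\epsilon\to0$.
\end{proof}

Suppose now that $\Phi=K(x,y)|t|^{p-2}t$, where $K$ is symmetric and $\Lambda^{-1}\le K\le\Lambda$. We use the following facts about an $(s,p)$-superharmonic function $u$ in $\Omega$, as defined in \cite{KKP}. It is locally bounded below, and each $\min\{u,k\}$ is a weak supersolution in $W^{s,p}_{\loc}(\Omega)$. Moreover, $u\in L^q(m)\cap W^{t,q}_{\loc}(\Omega)$ for every $t\in(0,s)$; see \cite[Theorem 1]{KKP}. Taking $t$ with $tq\ge sp-1$, we see that
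\begin{equation}\label{eqn:super-flux}
\iint|\delta u|^q|\delta\varphi|\,d\kappa<\infty\qquad(\varphi\in C_c^\infty(\Omega)).
\end{equation}
By dominated convergence, $\cL u\ge0$. Thus $\cL u$ is a Radon measure, the Riesz measure of $u$.

\begin{corollary}\label{cor:superharmonic}
Let $u$ and $v$ be $(s,p)$-superharmonic in $\Omega$, with Riesz measures $\cL u\le\cL v$. If, for every $\epsilon>0$, we have $u\le v+\epsilon$ almost everywhere in $\R^n$ outside a compact subset of $\Omega$, then $u\le v$ almost everywhere.
\end{corollary}
\begin{proof}
Let $N\Subset\Omega$, and let $0\le\varphi\in C_c^\infty(\Omega)$ be equal to one on $N$. For large $k$ we have $T_ku=\min\{u,k\}$ near $\spt\varphi$. Testing the supersolution $\min\{u,k\}$ with $\varphi(k-T_ku)$ gives
\[
[T_ku]_N^p\le Ck\iint|\delta u|^q|\delta\varphi|\,d\kappa .
\]
By \eqref{eqn:super-flux}, $u\in\cT_{\loc}(\Omega)$. The same holds for $v$, and Theorem \ref{thm:local} applies.
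\end{proof}

\subsection{Entire solutions}
We return to the general operators of Section \ref{sec:setting}.

\begin{theorem}\label{thm:entire}
Let $sp<n$, and let $\mu$ be a finite signed Radon measure on $\R^n$. There is exactly one measurable function $u$ such that $\cL u=\mu$ in $\R^n$ and
\begin{equation}\label{eqn:entire-class}
|\{|u|>k\}|<\infty\quad(k>0),\qquad M(u):=\sup_{k>0}k^{-1}[T_ku]^p<\infty .
\end{equation}
It is nondecreasing with respect to $\mu$.
\end{theorem}
\begin{proof}
Under \eqref{eqn:entire-class}, the Sobolev inequality gives
\begin{equation}\label{eqn:weak-type}
|\{|u|>k\}|\le C\big(M(u)k^{-q}\big)^{n/(n-sp)}.
\end{equation}
Hence $u\in\cT_{\loc}(\R^n)$, and every sequence of such functions with bounded $M$ satisfies the hypotheses of Lemma \ref{lem:integrability}(ii).

Let $u_j$ be the solution in $B(0,j)$ with $h=0$ and with the restriction of $\mu$ as datum. By \eqref{eqn:E1}, $M(u_j)\le C|\mu|(\R^n)$. By the Rellich theorem and \eqref{eqn:weak-type}, a subsequence converges almost everywhere. The limit satisfies \eqref{eqn:entire-class} by Fatou's lemma, and it solves the equation by Lemma \ref{lem:integrability}(ii).

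Now let $u$ and $v$ satisfy \eqref{eqn:entire-class} and $\cL u\le\cL v$. For $\epsilon>0$, the function $g=T_1((u-v-\epsilon)_+)$ vanishes outside a set of finite measure. Let $0\le\eta\in C_c^\infty(\R^n)$ be equal to one near the origin. Put
\[
Y^R(x)=R^{(n-sp)/q}(u(Rx),v(Rx)),\qquad g^R(x)=g(Rx).
\]
Apply \eqref{eqn:local-kato} to $u$ and $v+\epsilon$, with $\varphi=\eta(\cdot/R)$. After a change of variables, we obtain
\[
\iint\av{\eta(\cdot/R)}\,F\delta g\,d\kappa\le C\iint|\delta Y^R|^q\,\av{g^R}\,|\delta\eta|\,d\kappa .
\]
The scaling preserves $M$, and $g^R\to0$ in measure as $R\to\infty$. By Lemma \ref{lem:integrability}(ii), the right-hand side tends to zero. Fatou's lemma and \eqref{eqn:sign} show that $g$ is constant, and hence zero. Letting $\epsilon\to0$ gives $u\le v$, which proves uniqueness and monotonicity.
\end{proof}

\end{document}
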